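\documentclass[a4paper,11pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb,enumerate}

\newcommand{\K}{\mathbb{K}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\AGL}{\operatorname{AGL}}
\newcommand{\vp}{\varphi}
\newcommand{\ve}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\begin{document}

\title[Unbounded automorphism towers]{Central cocycles and unbounded automorphism towers of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

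\begin{abstract}
We construct a finite solvable group $G$ for which the orders of $G$, $\Aut(G)$, $\Aut(\Aut(G)),\dots$ increase strictly. Hence the automorphism tower of a finite group need not be eventually periodic. This answers a question of Scott and Problem 11.123 of the Kourovka Notebook.

All the finite terms of the tower are determined. We also show that their direct limit is infinite and has an uncountable automorphism group.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group. Its \emph{automorphism tower} is the sequence
\[ G_0\longrightarrow G_1\longrightarrow G_2\longrightarrow\cdots,\qquad G_0=G,\quad G_{n+1}=\Aut(G_n), \]
in which each arrow sends an element to the inner automorphism it defines. The tower is continued along the ordinals by taking direct limits at the limit stages. The first such limit is denoted by $G_\omega$.

A theorem of Wielandt \cite{Wi} from 1939 says that, if $G$ has trivial center, then the arrows are isomorphisms from some finite stage on. Versions of this theorem have been obtained for Lie algebras and for several classes of infinite groups; see for instance \cite{Sk,RR,Hu,T}. Hamkins \cite{H1} proved that the transfinite tower of every group terminates.

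For finite groups with non-trivial center much less is known. The dihedral group of order $8$ is isomorphic to its automorphism group, so the center may survive at all finite stages, and then Wielandt's theorem never applies. The basic question is:
\begin{itemize}
\item Is there a finite group whose tower $G_0,G_1,G_2,\dots$ contains infinitely many non-isomorphic groups?
\end{itemize}
Equivalently, one asks whether the tower can fail to be eventually periodic. This question goes back to Scott \cite{Sc} and it is Problem 11.123 in \cite{KM}. A stronger version is discussed in \cite{H2}:
\begin{itemize}
\item Is there a finite group $G$ such that $G_\omega$ is infinite?
\end{itemize}
As far as we know both have remained open. Recent constructions based on Lie algebras \cite{GJ,GOR} give fine control of $|\Aut(G)|$ for certain finite $p$-groups, but they concern a single step of the tower.

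We answer both questions in the affirmative. We exhibit a solvable group $G$ of order $2^9\cdot3^{37}$ such that every $G_n$ has a center of order $27$, the orders $|G_n|$ are strictly increasing, and
\[ |G_n|=3^{36n^3+O(n^2)}. \]
Moreover $G_\omega$ is infinite and $G_{\omega+1}$ has the cardinality of the continuum. See Theorem \ref{thm:main} and Corollary \ref{coro:omega}.

Our central cocycles resemble those used by Barrionuevo and Tirao \cite{BT} to deform Lie algebras. They produce cocycles $a_1^*\wedge a_2^*\otimes y$ out of linear forms that vanish on a subalgebra and an element $y$ that centralizes it, and they use them to move an abelian factor into the commutator. We work with groups, one degree lower. The cocycles $a^*\otimes y$, with $a^*$ a character and $y$ central, span $\Hom(G,Z(G))$ and give rise to the classical central automorphisms \cite{AY}. The new point is to choose an abelian normal subgroup $M$ of $G$ so that \emph{the cocycles $a^*\otimes y$ coming from $M$ span a new copy of $M$ inside $\Aut(G)$}. In this way a new center appears at each step, and it always lies in the commutator subgroup. This is done in Section 3.

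The other cocycles accumulate in a group with trivial center, which is responsible for the growth. Automorphisms of that group could act on $M$ and destroy the next center. In Section 4 we prove a rigidity property that prevents this and that passes from each step to the next one. The tower is computed in Section 5. The proofs use only standard facts on finite groups, and no machine computations.

\section{Some preliminaries}

Throughout, $\K$ is the field with three elements. Modules are finite dimensional left modules over $\K$, and tensor products are taken over $\K$. For a group $A$ we write $A^*=\Hom(A,\K)$. If $A$ acts on $V$, then $V^A$ is the space of fixed vectors and $C_A(V)$ is the kernel of the action.

\subsection{Modules and split extensions}\label{subsec:modules}

Let $\langle g\rangle$ be a group of order $3$. Extensions of free $\langle g\rangle$-modules are free, and so is the tensor product of a free module with any module. A free module has zero first cohomology, and it has no non-zero direct summand on which $g$ acts trivially.

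The following description is well known (see \cite{We}).

\begin{lemma}\label{lemma:wells}
Let $M$ be an $H$-module which is characteristic in $M\rtimes H$, and let $\mathcal P$ be the group of pairs $(\alpha,\beta)\in\GL(M)\times\Aut(H)$ such that $\alpha(hm)=\beta(h)\alpha(m)$ for all $h\in H$ and $m\in M$. Then
\[ \Aut(M\rtimes H)=Z^1(H,M)\rtimes\mathcal P, \]
where $(\alpha,\beta)$ acts on cocycles by $c\mapsto\alpha\circ c\circ\beta^{-1}$.
\end{lemma}

\begin{proof}
The maps induced by an automorphism on $M$ and on the quotient $H$ form a pair in $\mathcal P$. Sending a pair to the automorphism $(m,h)\mapsto(\alpha m,\beta h)$ is a section of this homomorphism. Its kernel consists of the maps $(m,h)\mapsto(m+c(h),h)$ with $c\in Z^1(H,M)$.
\end{proof}

\subsection{Three local rings}\label{subsec:rings}

Let
\[ R=\K[x]/(x^3),\qquad S=R[u]/(u^2),\qquad M=R[u]/(u^3), \]
and let
\[ U=1+xR,\qquad T=S^\times. \]
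The reduction of $f$ modulo $u$ is denoted by $\bar f\in R$. In the three rings every non-unit has cube zero. Hence each unit group is the direct product of $\{\pm1\}$ and an elementary abelian $3$-group. In particular $U$ has basis $1+x$, $1-x$; let $v_1,v_2$ be the dual basis of $U^*$. Moreover
\[ T=\{\pm1\}\times U\times(1+uR), \]
and through the projection onto $U$ we regard $U^*$ as a subspace of $T^*$. Notice that $R$, under multiplication, is a free $\langle1+x\rangle$-module.

The derivative $f\mapsto f'$ is well defined on $R$. We shall make constant use of the logarithmic derivative $\kappa(w)=w'/w$, viewed as an element of the free $R$-module
\[ Y=\Hom(U,R)=U^*\otimes R. \]
Explicitly,
\[ \kappa=v_1\otimes k_1+v_2\otimes k_2,\qquad k_1=(1+x)^{-1},\quad k_2=-(1-x)^{-1}. \]
Let $\theta=k_2/k_1=-1+x+x^2$. Then $1,\theta,\theta^2$ is a basis of $R$. In particular $\kappa:U\to R$ is injective.

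\begin{lemma}\label{lemma:kappa}
If $\gamma$ is a ring automorphism of $R$ and $(1\otimes\gamma)\kappa\in R\kappa$, then $\gamma=1$.
\end{lemma}

\begin{proof}
There is $r\in R$ with $\gamma(k_i)=rk_i$ for $i=1,2$. Hence $\gamma$ fixes $\theta$, which generates $R$.
\end{proof}

Let $\Gamma$ be the group of ring automorphisms of $S$ that preserve $uS$ and induce the identity on $S/uS$. Its elements are
\[ \gamma_{a,b}:\quad x\mapsto x+au,\quad u\mapsto bu\qquad(a\in R,\ b\in R^\times). \]
Thus $\Gamma\cong R\rtimes R^\times$ has order $2\cdot3^5$, and $[\Gamma,\Gamma]=\{\gamma_{a,1}:a\in R\}$ is a $3$-group. The action of $\Gamma$ on $T$ is given by
\begin{equation}\label{eqn:gamma}
\gamma_{a,b}\big(w(1+cu)\big)=w\big(1+(a\kappa(w)+bc)u\big),\qquad w\in U,\ c\in R.
\end{equation}

\begin{lemma}\label{lemma:T}
The $\Gamma$-module $T^*$ is faithful, $(T^*)^{[\Gamma,\Gamma]}=(T^*)^\Gamma=U^*$, and $\End_\Gamma(T^*)=\K$.
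\end{lemma}

\begin{proof}
The first two claims are immediate from \eqref{eqn:gamma}, since $k_1$ is a unit. For the third one, let $\phi$ be an endomorphism of the dual module $U\times(1+uR)\cong U\oplus R$. It commutes with $\gamma_{0,-1}$, so it preserves both summands. It commutes with every $\gamma_{0,b}$, so it acts on $R$ as multiplication by some $r$. It commutes with $\gamma_{1,1}$, so $\kappa(\phi w)=r\kappa(w)$ for $w\in U$. As $\kappa(U)=k_1(\K+\K\theta)$, both $r$ and $r\theta$ lie in $\K+\K\theta$. Therefore $r\in\K$, and $\phi=r$ because $\kappa$ is injective.
\end{proof}

\section{A module that reproduces itself}

Since $(x+u)^3=0$ in $M$, we may substitute $x+u$ for $x$ in any element of $R$. We make $M$ a $T$-module by setting
\[ t\cdot m=\frac{\bar t(x+u)}{\bar t(x)}\,m. \]
The action factors through $U$, and $w\in U$ acts as multiplication by an element congruent to $1+\kappa(w)u$ modulo $u^2$. So $U$ acts faithfully. The elements $1+x$ and $1-x$ act exactly as multiplication by $1+k_1u$ and $1+k_2u$. It follows that $M$ is free over $\langle1+x\rangle$ and that
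\[ [M,T]=uM,\qquad M^T=M^{\langle1+x\rangle}=u^2M. \]

Given a linear form $a^*$ on $M$ vanishing on $uM$ and $y\in u^2M$, the map $a^*\otimes y:m\mapsto a^*(m)y$ commutes with $T$. These maps span
\[ N=\Hom_\K(M/uM,\,u^2M)\subseteq\End_T(M). \]
Since $N^2=0$, the set $1+N$ is a group isomorphic to $N$.

\begin{theorem}\label{thm:reproduce}
The space $N$ is an ideal of $\End_T(M)$ with quotient $S$, and
\[ \Aut_T(M)=(1+N)\rtimes T\cong M\rtimes T. \]
Here $t\in T$ is embedded in $\Aut_T(M)$ as multiplication by a lift of $t$ to $M^\times$.
\end{theorem}

\begin{proof}
Let $\phi\in\End_T(M)$. It commutes with $k_1u$ and $k_2u$, so it preserves $uM=k_1uM$, and
\[ \phi(\theta k_1um)=\phi(k_2um)=k_2u\,\phi(m)=\theta\,\phi(k_1um). \]
Hence the restriction of $\phi$ to $uM$ commutes with $\theta$ and $k_1u$, which generate the ring $M$. As $uM$ is a cyclic $M$-module, this restriction is multiplication by some $f\in M$. Now $\psi=\phi-f$ vanishes on $uM$, and $k_1u\,\psi(m)=\psi(k_1um)=0$. So $\psi\in N$. This shows that $\End_T(M)=M+N$. Clearly $N$ is an ideal and $M\cap N=u^2M$, so that the quotient is $S$.

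By the structure of the unit groups, $M^\times\to T$ has a section which is a homomorphism. This gives $\Aut_T(M)=(1+N)\rtimes T$.

Finally, identify $M/uM$ and $u^2M$ with $R$. Then $N=\End_\K(R)$, and $t$ acts on it by $\psi\mapsto\bar t\psi\bar t^{-1}$. The $R$-module $\Hom_\K(R,\K)$ is free of rank one. Hence $N\cong R\otimes R$, with $t$ acting as multiplication by $\bar t\otimes\bar t^{-1}$. The ring isomorphism $R\otimes R\to M$ given by $x\otimes1\mapsto x+u$ and $1\otimes x\mapsto x$ turns this into the action of $T$ on $M$.
\end{proof}

Next we compute the cocycles with values in $M$. We identify $r\in R$ with $ru^2\in M$.

\begin{proposition}\label{prop:cocycles}
Let $D$ be a finite group acting trivially on $M$, and let $e\in Z^1(T\times D,M)$ be the coboundary $h\mapsto h\cdot1-1$. All cocycles take values in $uM$, so that $\End_T(M)$ acts on them through $S$. As an $R$-module
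\[ Z^1(T\times D,M)=Re\oplus(D^*\otimes R)\oplus(T^*\otimes R), \]
with $Re\cong R$. Moreover $ue=\kappa$, and $u$ kills the last two summands.
\end{proposition}

\begin{proof}
Let $c$ be a cocycle and $g=1+x$. Since $M$ is free over $\langle g\rangle$, after subtracting a coboundary we have $c(g)=0$. As $g$ is central,
\[ g\cdot c(h)=c(gh)=c(hg)=c(h) \]
for all $h$. Thus $c$ takes values in $u^2M$, and so it is a homomorphism $T\times D\to R$.

The coboundaries form the module $Se$, and $(ue)(w)=\kappa(w)u^2$ for $w\in U$; that is, $ue=\kappa$. For $f\in R$ we have $(fe)(g)=fk_1u$, which lies in $u^2M$ only if $f=0$. All the statements follow.
\end{proof}

\subsection{The family of groups}

An \emph{admissible pair} $(D,V)$ consists of a finite group $D$ and a $D$-module $V$, containing $U^*$ as a subspace, such that:
\begin{enumerate}[(1)]
\item $Z(D)=1$, and every automorphism of $D$ that preserves $C_D(V)$ is inner.
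\item $[D,D]$ acts on $V$ through a $3$-group, and $V^{[D,D]}=V^D=U^*$.
\item $\End_D(V)=\K$.
\end{enumerate}

Given such a pair and an integer $s\ge0$, consider the free $R$-module
\[ W=W(V,s)=W_1\oplus W_2\oplus W_3,\qquad W_1=Re,\quad W_2=R^s,\quad W_3=V\otimes R. \]
Notice that $\kappa\in Y\subseteq W_3$. Following Proposition \ref{prop:cocycles}, we make $W$ an $S$-module by
\[ ue=\kappa,\qquad u(W_2\oplus W_3)=0. \]
It is faithful, since $Se\cong S$. The group $D$ acts trivially on $W_1\oplus W_2$ and through $V$ on $W_3$. This action is $S$-linear, because $D$ fixes $\kappa$. We define
\[ H=W\rtimes(T\times D),\qquad G(D,V,s)=M\rtimes H, \]
where $T=S^\times$ acts on $W$ by scalars and $H$ acts on $M$ through $T$.

\begin{example}\label{ex:start}
Let
\[ D_0=S_3\times S_4\times\AGL_2(3). \]
Each factor has trivial center and only inner automorphisms. [For $\AGL_2(3)$: an automorphism preserves the translations. Up to an inner one it fixes the element $-1$ of $\GL_2(3)$, and so it preserves its centralizer $\GL_2(3)$. It is then determined by its restriction to the translations, which lies in $\GL_2(3)$.] The factors are pairwise non-isomorphic, and they are directly indecomposable since each has a unique minimal normal subgroup. By the Krull--Remak--Schmidt theorem every automorphism of $D_0$ preserves them, and therefore it is inner.

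Each of the three factors maps onto $S_3\cong\K\rtimes\{\pm1\}$. Let $v_3=v_1+v_2$ and
\[ V_0=U^*\oplus\langle f_1,f_2,f_3\rangle. \]
Let the $i$-th factor act through $S_3$ by the maps $f_i\mapsto\pm f_i+cv_i$, $c\in\K$, fixing $U^*$ and $f_j$ for $j\ne i$. Condition (2) is clear. An endomorphism of $V_0$ commutes with the three sign changes, so it multiplies each $f_i$ by a scalar. Then it multiplies $v_i$ by the same scalar, and $v_3=v_1+v_2$ forces the three scalars to agree. Hence $(D_0,V_0)$ is admissible.

The group $G(D_0,V_0,0)$ is solvable, of order
\[ |M|\,|W|\,|T|\,|D_0|=3^9\cdot3^{18}\cdot(2\cdot3^5)\cdot(2^8\cdot3^5)=2^9\cdot3^{37}. \]
\end{example}

\section{Rigidity of the centerless part}

In this section $(D,V)$ is an admissible pair and $s\ge0$. We determine the automorphisms of $H$ that are needed to apply Lemma \ref{lemma:wells}, and we show that they give rise to a new admissible pair.

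\begin{notation}
We denote by $p_i$ the projection of $W$ onto $W_i$, and we set
\[ W'=W_2\oplus W_3=\ker u,\qquad Q=W^D=W^{[D,D]}=W_1\oplus W_2\oplus Y. \]
\end{notation}

\subsection{An algebra of differential operators}

The module $V$ has no non-zero trivial quotient, since otherwise it would have an endomorphism of rank one. Therefore $\End_D(W)$ consists of the $\K$-linear maps that send $W_1\oplus W_2$ into $Q$ and act on $W_3$ as $1\otimes f$, for some $f\in\End_\K(R)$. In particular,
\begin{equation}\label{eqn:faithful}
\End_D(W)\text{ acts faithfully on }Q.
\end{equation}

Let $\Lambda_0$ be the algebra of the $R$-linear elements of $\End_D(W)$ that preserve $W'$. It contains $S$ and it is block triangular. Its diagonal blocks are $R$, $\End_R(R^s)$ and $R$, and its other blocks are $\Hom_R(W_1,W_2)$, $\Hom_R(W_2,Y)$ and $\Hom_R(W_1,Y)$. Define $\partial\in\End_D(W)$ by
\[ \partial(fe)=f'\kappa\quad(f\in R),\qquad\partial(W')=0, \]
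and let
\[ \Lambda=\Lambda_0\oplus R\partial. \]
Each $\lambda\in\Lambda$ acts on $W/W'$ and on $W_3$ as multiplication by elements $r_1(\lambda)$ and $r_3(\lambda)$ of $R$, respectively. For $\lambda\in\Lambda_0$ we have
\[ \lambda\partial=r_3(\lambda)\partial,\qquad\partial\lambda=r_1(\lambda)\partial+r_1(\lambda)'u,\qquad\partial^2=0. \]
So $\Lambda$ is an algebra and $r_1,r_3$ are algebra homomorphisms. Let
\[ \Pi=\Lambda^\times. \]
The algebra $\Lambda$ is spanned by nilpotent and idempotent elements, and $1+\lambda$ is a unit for any such $\lambda$. Hence $\Pi$ spans $\Lambda$. Likewise $T$ spans $S$.

\begin{lemma}\label{lemma:submodules}
Let $L$ be a $(\Pi\times D)$-submodule of $W$.
\begin{enumerate}[(1)]
\item If $L\ne0$, then $L\cap Y\ne0$.
\item If $L+W'=W$, then $Q\subseteq L$.
\end{enumerate}
\end{lemma}

\begin{proof}
Notice that $L$ is a $\Lambda$-submodule. If $L\ne0$, it contains some $0\ne q\in Q$, because $[D,D]$ acts through a $3$-group. If $q\notin Y$, there is an $R$-linear map $W_1\oplus W_2\to Y$ which, extended by zero on $W_3$, does not kill $q$. This map lies in $\Lambda$, and (1) follows. For (2), apply to $L$ the $R$-linear maps $W_1\to Q$, extended by zero on $W'$.
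\end{proof}

\begin{lemma}\label{lemma:normalizer}
The group $\Pi$ normalizes $S$, and conjugation defines an epimorphism $\pi:\Pi\to\Gamma$, given by
\begin{equation}\label{eqn:pi}
\pi(\lambda)=\gamma_{a/r_1(\lambda),\;r_3(\lambda)/r_1(\lambda)}\qquad\text{for }\lambda\in\Pi\cap(\Lambda_0+a\partial).
\end{equation}
Moreover, if $\alpha\in\Aut_D(W)$ normalizes $T$ or $\Pi$, then $\alpha\in\Pi$.
\end{lemma}

\begin{proof}
Since $\partial x-x\partial=u$, for $\lambda\in\Lambda_0+a\partial$ we have
\[ \lambda x=x\lambda+au,\qquad\lambda u=r_3(\lambda)u,\qquad u\lambda=r_1(\lambda)u. \]
This gives \eqref{eqn:pi}, and $\pi$ is clearly onto.
\smallskip

\noindent{\bf Case 1:} $\alpha$ normalizes $T$. Then it induces a ring automorphism $\gamma$ of $S$. As $\alpha$ preserves $W_3$, whose annihilator is $uS$, the automorphism $\gamma$ preserves $uS$ and induces an automorphism $\bar\gamma$ of $R$. On $W_3$ we have $\alpha=1\otimes f$ with $f$ a $\bar\gamma$-semilinear bijection, so $f=r\bar\gamma$ for some $r\in R^\times$. Since $\alpha$ preserves $uW=R\kappa$, Lemma \ref{lemma:kappa} gives $\bar\gamma=1$; that is, $\gamma\in\Gamma$. After multiplying $\alpha$ by an element of $\Pi$, we may assume that it is $S$-linear. Then it preserves $W'=\ker u$ and so it lies in $\Lambda_0$.
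\smallskip

\noindent{\bf Case 2:} $\alpha$ normalizes $\Pi$, and hence $\Lambda$. The $\Lambda$-module $W/W_3$ is generated by any element whose $e$-coordinate is a unit, so it has a unique simple quotient. All the composition factors of $W/W'$ are isomorphic to that quotient. None of those of $W'/W_3$ is, since $p_1$ kills them. So $W'/W_3$ is the largest submodule with no composition factor isomorphic to the simple quotient. By this description $\alpha$ preserves $W'$, and it is block triangular.

The element $\lambda=\sum_ip_i\,(\alpha p_i\alpha^{-1})$ lies in $\Lambda$, and $\lambda\alpha=\sum_ip_i\alpha p_i$ is invertible. Thus $\lambda\in\Pi$, and we may assume that $\alpha$ is block diagonal. Its first and third blocks normalize $R$. Multiplying by a diagonal element of $\Pi$, we may also assume that
\[ \alpha(fe)=\sigma(f)e,\qquad\alpha|_{W_3}=1\otimes\tau, \]
for ring automorphisms $\sigma,\tau$ of $R$. Now $p_3\Lambda p_1$ is the space of maps
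\begin{equation}\label{eqn:corner}
f\mapsto fy+af'\kappa\qquad(y\in Y,\ a\in R),
\end{equation}
and it is stable under $\ell\mapsto(1\otimes\tau)\,\ell\,\sigma^{-1}$.

Taking $\ell(f)=v_1\otimes f$, we find that $f\mapsto v_1\otimes\tau\sigma^{-1}(f)$ has the form \eqref{eqn:corner}. Evaluating at $1$ gives $y=v_1\otimes1$, and the $v_2$-component of the value at $x$ gives $a=0$. Hence $\sigma=\tau$.

Taking $\ell(f)=f'\kappa$, we obtain a map that vanishes at $1$ and sends $\tau(x)$ to $(1\otimes\tau)\kappa$. By \eqref{eqn:corner} its image lies in $R\kappa$. Hence $\tau=1$, by Lemma \ref{lemma:kappa}.

Finally, $p_2\Lambda p_1=\Hom_R(W_1,W_2)$ is stable under composition with $\alpha|_{W_2}$, so $\alpha|_{W_2}$ is $R$-linear. Therefore $\alpha\in\Pi$.
\end{proof}

\subsection{The next admissible pair}

Let
\[ X=W\rtimes(\Pi\times D). \]
It contains $H$ as a normal subgroup. We extend $\pi$, $r_1$ and $r_3$ to $X$ through the projection onto $\Pi$, and we denote by $\iota$ the involution $-1\in T$. Since $\iota$ inverts $W$, and by \eqref{eqn:faithful},
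\[ [X,\iota]=W,\qquad C_X(\iota)=\Pi\times D,\qquad C_X(Q)=WD. \]
An element that centralizes $\iota$ and $Q$ lies in $D$. As $Z(D)=1$, we get
\begin{equation}\label{eqn:centerless}
C_X(H)=1,\quad\text{and in particular}\quad Z(H)=Z(X)=1.
\end{equation}

\begin{lemma}\label{lemma:inner}
Let $P=T$ or $P=\Pi$. An automorphism $\vp$ of $W\rtimes(P\times D)$ that preserves $W$ and $Q$ is conjugation by an element of $X$.
\end{lemma}

\begin{proof}
It preserves $WD$, the centralizer of $Q$. It also preserves $WP$, because $P$ is the centralizer of $D$ in $P\times D$. Hence $\vp(\iota)$ is an element of $WP$ that inverts $W$, so it lies in $W\iota$ and it is conjugate to $\iota$ under $W$. We may then assume that $\vp(\iota)=\iota$, so that $\vp$ preserves $P\times D$, $P$ and $D$.

The restriction of $\vp$ to $D$ preserves $C_D(W)=C_D(V)$. So it is inner, and we may assume that it is the identity. Now $\alpha=\vp|_W$ lies in $\Aut_D(W)$, and $\vp(\lambda)=\alpha\lambda\alpha^{-1}$ for all $\lambda\in P$. By Lemma \ref{lemma:normalizer} $\alpha\in\Pi$, and $\vp$ is conjugation by $\alpha$.
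\end{proof}

The next lemma allows us to recognize $W$ without any information on the normal subgroups of $D$.

\begin{lemma}\label{lemma:free}
Let $L\le H$ be an elementary abelian $3$-subgroup normalized by $T$. If $L$ is a free $\langle g\rangle$-module for some $1\ne g\in U$, then $L\le W$.
\end{lemma}

\begin{proof}
We have $L=C_L(\iota)\times[L,\iota]$, and $g$ normalizes both factors. The first one lies in $C_H(\iota)=T\times D$, so $g$ acts trivially on it. Since $L$ is free, this factor is trivial. Thus $L=[L,\iota]\le W$.
\end{proof}

\begin{proposition}\label{prop:H}
Conjugation identifies $X$ with the group of automorphisms of $H$ that preserve $K=C_H(M)$. All of them act trivially on $H/K$.
\end{proposition}

\begin{proof}
The subgroup $K$ is the kernel of the projection $H\to T\to U$. By \eqref{eqn:gamma}, $X$ preserves $K$ and acts trivially on $H/K$. It acts faithfully on $H$ by \eqref{eqn:centerless}.

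Let $\vp\in\Aut(H)$ preserve $K$. Take $g\in U$ with $gK=\vp(1+x)K$. Then $h=\vp^{-1}(g)$ lies in $(1+x)K$ and has order $3$. So $h$ acts on $W/W'$ and on $W_2$ as $1+x$, and on $W_3$ as $d\otimes(1+x)$ for some $d\in D$ with $d^3=1$. By \ref{subsec:modules}, $W$ is free over $\langle h\rangle$. Thus $\vp(W)$ is free over $\langle g\rangle$, and $\vp(W)=W$ by Lemma \ref{lemma:free}.

Since $[H,H]=W[D,D]$, the subgroup $Q=C_W([H,H])$ is preserved too, and Lemma \ref{lemma:inner} applies.
\end{proof}

\begin{proposition}\label{prop:X}
The pair $(X,T^*)$, where $X$ acts on $T^*$ through $\pi:X\to\Gamma$, is admissible.
\end{proposition}

\begin{proof}
By Lemma \ref{lemma:T} and \eqref{eqn:centerless}, it remains to show that an automorphism $\vp$ of $X$ that preserves $\ker\pi$ is inner. By Lemma \ref{lemma:inner} it is enough to see that it preserves $Q$ and $W$.
\smallskip

\noindent{\bf Step 1:} $\vp(Q)\le W$. The involution $j=\vp(\iota)$ inverts $\vp(W)=[X,j]$. Hence the $(-1)$-eigenspace of $j$ in $W$ is the $X$-submodule $L=W\cap\vp(W)$. Since $\iota\in\ker\pi$, also $j\in\ker\pi$, and by \eqref{eqn:pi}
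\[ r_1(j)=r_3(j)=\pm1. \]

Suppose that the sign is $+1$. Then $L\cap Y=0$, so that $L=0$ by Lemma \ref{lemma:submodules}. As $W$ and $\vp(W)$ are normal and $[X,\iota]=W$, it follows that $\vp(W)$ centralizes both $W$ and $\iota$. So $\vp(W)\le D$, and
\[ \Pi\le C_X(\vp(W))=\vp(C_X(W))\le\vp(\ker\pi)=\ker\pi, \]
which is false.

Therefore the sign is $-1$ and $L+W'=W$. By Lemma \ref{lemma:submodules}, $Q\le\vp(W)$. The same argument for $\vp^{-1}$ gives $\vp(Q)\le W$.
\smallskip

\noindent{\bf Step 2:} $\vp(Q)=Q$ and $\vp(Y)=Y$. Let $\ve_1,\ve_3:X\to\{\pm1\}$ be the reductions of $r_1,r_3$ modulo $x$. The composition factors of the $X$-modules $W/W'$ and $Y$ are one dimensional, with characters $\ve_1$ and $\ve_3$ respectively. On the other hand, $\ve_1$ does not occur in $W'$ and $\ve_3$ does not occur in $Q/Y$, as one sees from the action of $1-2p_1$ and $1-2p_3$.

By Lemma \ref{lemma:submodules}, all the minimal submodules of $W$ lie in $Y$. By Step 1 they are permuted by $\vp$, so $\ve_3\circ\vp=\ve_3$. By \eqref{eqn:pi}, $\ve_1\ve_3$ comes from the only non-trivial homomorphism $\Gamma\to\{\pm1\}$. So it is $\vp$-invariant, and $\ve_1\circ\vp=\ve_1$.

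Consequently $\ve_1$ occurs three times in $\vp(Q)$, as it does in $Q$. This forces $\vp(Q)+W'=W$, and then $\vp(Q)=Q$ by Lemma \ref{lemma:submodules}. All the composition factors of $\vp(Y)\le Q$ have character $\ve_3$, so $\vp(Y)=Y$.
\smallskip

\noindent{\bf Step 3:} $\vp(W)=W$. By Step 2, $\vp$ preserves $C_X(Y)$, which is the kernel of $r_3:X\to R^\times$. As $r_3(\vp(1+x))$ has order $3$, there is $g\in U$ with $r_3(g)=r_3(\vp(1+x))$. Then $h=\vp^{-1}(g)$ has order $3$ and $r_3(h)=1+x$. So $h$ acts on $W_3$ as $d\otimes(1+x)$ with $d^3=1$, and $W_3$ is free over $\langle h\rangle$.

Hence the normal subgroup $\vp(W_3)$ is free over $\langle g\rangle$. It lies in $\vp(C_X(Q))=WD\le H$, so that $\vp(W_3)\le W$ by Lemma \ref{lemma:free}. Since $W=Q+W_3$, the proof is complete.
\end{proof}

\section{The automorphism tower}

\subsection{Main results}

We can now show that the family of groups $G(D,V,s)$ is closed under taking automorphism groups.

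\begin{theorem}\label{thm:step}
Let $(D,V)$ be an admissible pair, $s\ge0$ and $X=W(V,s)\rtimes(\Pi\times D)$. Then $G(D,V,s)$ has center $u^2M$, the pair $(X,T^*)$ is admissible, and
\[ \Aut\big(G(D,V,s)\big)\cong G(X,T^*,\dim D^*). \]
\end{theorem}

\begin{proof}
Admissibility is Proposition \ref{prop:X}. Let $G=M\rtimes H$. The group $H$ acts on $M$ through a $3$-group and $Z(H)=1$. Hence $Z(G)=M^T=u^2M$, and $M$ is the last term of the upper central series of $G$. In particular $M$ is characteristic and Lemma \ref{lemma:wells} applies.

If $(\alpha,\beta)\in\mathcal P$, then $\beta$ preserves $K=C_H(M)$, so $\beta\in X$ by Proposition \ref{prop:H}. For every $\beta\in X$, the elements $h$ and $\beta(h)$ act in the same way on $M$. Therefore
\[ \mathcal P=\Aut_T(M)\times X=\big((1+N)\rtimes T\big)\times X. \]

The restriction to $W$ of a cocycle $H\to M$ is a homomorphism of $H$-modules. It vanishes, since $\iota$ inverts $W$ and acts trivially on $M$. So by Proposition \ref{prop:cocycles}
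\[ Z^1(H,M)=Z^1(T\times D,M)=Re\oplus(D^*\otimes R)\oplus(T^*\otimes R). \]
On this $S$-module $1+N$ acts trivially and $T$ acts by scalars. The group $X$ fixes every coboundary, because it acts trivially on $H/K$. On $H/W=T\times D$ it acts through $\pi$ on the first factor and by inner automorphisms on the second one. So it fixes $D^*$ pointwise and acts on $T^*$ through $\pi$.

Thus $Z^1(H,M)=W(T^*,\dim D^*)$ as a $(T\times X)$-module. Since $1+N\cong M$ as a $T$-module, by Theorem \ref{thm:reproduce}, we conclude that
\[ \Aut(G)\cong\big(M\oplus W(T^*,\dim D^*)\big)\rtimes(T\times X)=G(X,T^*,\dim D^*).\qedhere \]
\end{proof}

\begin{theorem}\label{thm:main}
Let $G=G(D_0,V_0,0)$ be the solvable group of order $2^9\cdot3^{37}$ of Example \ref{ex:start}, and let $G_0,G_1,G_2,\dots$ be its automorphism tower. Then $|Z(G_n)|=27$ and $|G_n|<|G_{n+1}|$ for all $n\ge0$. Moreover
\[ \log_3|G_n|=36n^3+O(n^2). \]
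\end{theorem}

\begin{proof}
By Theorem \ref{thm:step} and induction, $G_n\cong G(D_n,V_n,s_n)$ with $(D_n,V_n)$ admissible, where $s_0=0$ and
\begin{equation}\label{eqn:recursion}
D_{n+1}=W(V_n,s_n)\rtimes(\Pi_n\times D_n),\qquad V_{n+1}=T^*,\qquad s_{n+1}=\dim D_n^*.
\end{equation}
Here $\Pi_n$ is the group $\Pi$ associated with $(D_n,V_n,s_n)$. We have $s_1=0$ and $D_{n+1}^*=\Pi_n^*\oplus D_n^*$, so the sequence $s_n$ is non-decreasing. Since $\dim V_n=5$ for all $n$,
\[ |G_n|=2\cdot3^{32+3s_n}\,|D_n|, \]
which is strictly increasing by \eqref{eqn:recursion}.

It remains to estimate the growth. If $\lambda$ lies in a single off-diagonal block of $\Lambda$, then $1+\lambda$ is conjugate to its inverse by a diagonal matrix of signs. So it is killed by every homomorphism $\Pi\to\K$. The same holds for the elementary matrices of $\GL_s(R)$, which generate $\SL_s(R)$. Hence the homomorphisms $\Pi\to\K$ are those that factor through the determinants of the diagonal blocks. As $\dim(R^\times)^*=2$, we get $\dim\Pi^*=4$ if $s=0$ and $\dim\Pi^*=6$ if $s>0$. Therefore
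\[ s_0=s_1=0,\qquad s_2=4,\qquad s_n=6n-10\quad(n\ge3). \]
Finally $\log_3(|D_{n+1}|/|D_n|)=3s_n^2+O(s_n+1)=108n^2+O(n)$, and the estimate follows by summation.
\end{proof}

\subsection{The transfinite tower}

By \eqref{eqn:recursion} the groups $D_n$ form a strictly increasing chain. We show that its union is the first infinite term of the tower.

\begin{corollary}\label{coro:omega}
Let $G$ be as in Theorem \ref{thm:main}. Then $G_\omega\cong\bigcup_nD_n$ is an infinite locally finite group with trivial center, and $G_{\omega+1}=\Aut(G_\omega)$ has cardinality $2^{\aleph_0}$.
\end{corollary}

\begin{proof}
Write $G_n=M\rtimes H_n$ and $K_n=C_{H_n}(M)$, so that $C_{G_n}(M)=M\times K_n$. We follow the map $G_n\to G_{n+1}$ through the proof of Theorem \ref{thm:step}.

An element $h\in K_n$ goes to the pair $(1,h)$. So $K_n$ is sent into $D_{n+1}\le K_{n+1}$, and on $D_n$ this is the inclusion given by \eqref{eqn:recursion}. The subgroup $M$ goes to the coboundaries, which lie in $K_{n+1}$. Every inner automorphism acts trivially on $M/uM$ and on $u^2M$, so it centralizes $1+N$. Altogether the maps of the tower restrict to
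\[ G_n\longrightarrow M\times K_{n+1}\longrightarrow K_{n+2}\longrightarrow D_{n+3}. \]
Hence $G_\omega\cong\bigcup_nD_n$. Its center is trivial because that of each $D_n$ is.

Let $\iota_n=-1\in\Pi_n\le D_{n+1}$. It centralizes $D_n$ but not $D_{n+1}$. Given a set $I$ of non-negative integers, let $\vp_I$ act on $D_m$ as conjugation by $\prod_{n\in I,\,n<m}\iota_n$. These maps are compatible and define an automorphism of $G_\omega$. If $n$ is the least integer that lies in exactly one of the sets $I$ and $J$, then $\vp_I$ and $\vp_J$ differ on $D_{n+1}$. So $G_\omega$ has at least $2^{\aleph_0}$ automorphisms, and it has no more since it is countable.
\end{proof}

\end{document}
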